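# One blow-up kills Watanabe's families: the Lin–Xie conjecture and non-smoothable 4-manifold bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin and Xie conjectured that Watanabe's exotic families of 4-discs remain rationally nontrivial when inserted into any oriented 4-manifold. We disprove this. All the families die rationally in $\mathbb{CP}^2$, in $S^2\times S^2$, and in any connected sum with one of these. Among closed simply connected 4-manifolds, the conjecture holds exactly for the homotopy spheres. It also holds for closed nonpositively curved manifolds of signature zero. As a consequence, every closed simply connected smooth 4-manifold with $b_2>0$ is the fibre of a non-smoothable topological bundle over $S^3$.

## 1. Introduction

Throughout, $X$ is a compact, connected, oriented smooth 4-manifold, and $k\ge2$. Diffeomorphisms, homeomorphisms and bundle trivializations are relative to the boundary.

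Let $\mathcal A_k$ be the rational vector space of connected trivalent graphs with $2k$ vertices, modulo IHX and the sign relation for even dimensions. It is one-dimensional for $k=2,5,9$. Watanabe [W1, W2] associates to each such graph $\Gamma$, with some auxiliary choices, a class
$$\alpha_\Gamma\in\pi_kB\mathrm{Diff}(D^4)\otimes\mathbb Q .$$
Let $\mathcal W_k$ be the span of all these classes. Watanabe proved that Kontsevich's configuration space integrals give a surjection $I:\mathcal W_k\to\mathcal A_k$. This disproved the 4-dimensional Smale conjecture.

An embedding $D^4\subset X$ sends $\alpha\in\mathcal W_k$ to a class $\alpha^X\in\pi_kB\mathrm{Diff}(X)\otimes\mathbb Q$.

**Conjecture** (Lin–Xie [LX, Conjecture 1.13]). For every $X$ and every $\alpha\in\mathcal W_k$ with $I(\alpha)\ne0$, one has $\alpha^X\ne0$.

### Previous results

The conjecture holds for $D^4$ and $S^4$ by Watanabe's theorem. Lin and Xie proved the following.

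- The degree 2 class is nonzero in the space of smooth structures on every $X$. Hence $\mathrm{Diff}(X)\to\mathrm{Homeo}(X)$ is either not rationally injective on $\pi_1$ or not rationally surjective on $\pi_2$ [LX, Theorem 1.11]. The conjecture predicts the first alternative.
- For $X=\#^n(S^2\times S^2)$ with $n$ large, the image of $\alpha^X$ in *homology* vanishes [LX, Remark 1.14].
- For some fixed $n$ and every closed $X$, there is a non-smoothable topological bundle over a 3-manifold with fibre $X\#n(S^2\times S^2)$ [LX, Theorem 1.7 and Remark 1.8].

Gauge theory gives non-smoothable bundles for many fibres of nonzero signature [KKN, Ba]. It also shows that $\pi_1\mathrm{Diff}(K3)\to\pi_1\mathrm{Homeo}(K3)$ is not surjective [BK].

### New results

Let $\lambda:\pi_2X\times\pi_2X\to\mathbb Z[\pi_1X]$ be the equivariant intersection form. Consider the condition
$$\sum_{i=1}^n\lambda(a_i,b_i)=m\quad\text{for some }a_i,b_i\in\pi_2X\text{ and some integer }m>0.\tag{$*$}$$
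It holds for every closed $X$ with finite fundamental group and $b_2(X)>0$ (Lemma 6). It passes from $X$ to any connected sum $X\#Y$.

The class $\alpha_\Gamma^X$ comes from an explicit $X$-bundle $E^\Gamma_X$ over the torus $T^k$, recalled in Section 2.

**Theorem A.** *If $X$ satisfies $(*)$, then $\alpha^X=0$ for all $k$ and all $\alpha\in\mathcal W_k$. If moreover $w_2$ vanishes on all the $a_i$ and $b_i$, then $E^\Gamma_X$ becomes smoothly trivial on an $m$-fold cover of $T^k$.*

For $S^2\times S^2$ and $K3$ one can take $m=1$ in the last statement, so the bundle itself is trivial. For $\mathbb{CP}^2$ one can take $m=4$.

**Theorem B.**

1. *A closed simply connected $X$ satisfies the conjecture if and only if it is a homotopy 4-sphere.*
2. *A closed $X$ with a metric of nonpositive sectional curvature satisfies the conjecture for $k=2$, and for all $k$ if its signature is zero.*

Thus Watanabe's classes survive in $T^4$ and in closed hyperbolic 4-manifolds, and die after one blow-up.

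**Theorem C.** *Suppose $X$ satisfies $(*)$.*

1. *The map $\pi_2\mathrm{Diff}(X)\otimes\mathbb Q\to\pi_2\mathrm{Homeo}(X)\otimes\mathbb Q$ is not surjective. If $X$ has nonempty boundary or zero signature, the cokernel in degree $k$ has dimension at least $\dim\mathcal A_k$.*
2. *If $X$ is closed and simply connected, there is a topological $X$-bundle over $S^3$ whose vertical tangent microbundle has no vector bundle structure. It is therefore not smoothable, for any smooth structure on the fibre.*

Part 2 applies to every closed simply connected $X$ with $b_2>0$, including $\mathbb{CP}^2$ and $S^2\times S^2$, with no stabilization.

**Corollary D.** *Let $\mathrm{Emb}(S^2,\mathbb{CP}^2)$ be based at a projective line. The cokernel of*
$$\pi_k\mathrm{Diff}(\mathbb{CP}^2)\otimes\mathbb Q\to\pi_k\mathrm{Emb}(S^2,\mathbb{CP}^2)\otimes\mathbb Q$$
*has dimension at least $\dim\mathcal A_k$. In particular it is nonzero for $k=2,5,9$.*

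We do not classify the manifolds satisfying the conjecture for arbitrary fundamental groups.

### Method

The key idea comes from Gay's study of the theta graph diffeomorphism [G]. He splits a loop of attaching circles into elementary spinnings. He then discards each factor in which one handle pair cancels, because that cancellation triggers all the others. We use this strategy for arbitrary graphs, but we factor the loop into *commutators*. One entry of each commutator dies by a chain of cancellations.

We express the cancellations in terms of claspers, as in Habiro's calculus [H]. The commutator formula is a two-arc version of one due to Kosanović and Teichner [KT, Proposition 3.9]. The vanishing was suggested by the graph complexes of [FNW], whose differential cuts edges using the intersection form. Theorem B(2) uses a rescaling trick in the spirit of Farrell and Hsiang [FH].

## 2. Watanabe's bundles and cancellation

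We recall the construction from [W1, §4], [W2, §3] and [BW, §2].

Let $\Gamma$ be a connected trivalent graph with $2k$ vertices and no self-loops, embedded in a ball $D\subset\operatorname{int}X$. Put a small Hopf link $S^1\sqcup S^2$ in the middle of each edge, and attach one component to each half of the edge. These components are the *leaves*. They are arranged so that each vertex has either one sphere leaf (*type I*) or two (*type II*). There are then $k$ vertices of each type.

Each leaf bounds a standard disc near the middle of its edge. This disc frames the leaf and meets the other leaf of that edge once.

Let $V_v$ be a thin regular neighbourhood of the vertex $v$, its half-edges and its three leaves. The $V_v$ are disjoint. Each is identified with the exterior of a standard three-component framed string link in $D^4$, so that the leaves become meridians. A sphere leaf corresponds to an arc, and a circle leaf to a 2-disc.

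For a leaf $L$ of $v$, let $H_L\subset X$ be its thickened spanning disc, regarded as a handle attached to $V_v$. Attaching $H_L$ fills in the corresponding component of the string link.

Surgery at a type I vertex replaces $V_v$ by the exterior of the Borromean string link $D^2\sqcup D^2\sqcup D^1$.

At a type II vertex, the standard link consists of two arcs $A,B$ and a disc $C$. Surgery replaces $V_v$ by the family of exteriors of a based loop $\gamma$ of framed string links. In this loop one arc spins around a sphere. The sphere consists of two oppositely oriented meridian spheres of the other arc, joined by a tube passing once around $C$ (compare [G, §§2–3]).

We use only two standard properties of these links.

- **(F1)** After any one component is deleted, the framed link, or loop of framed links, can be deformed to the constant standard one. So for every leaf $L$ of $v$, the surgered $V_v\cup H_L$ is isomorphic, relative to its boundary, to the unsurgered product family.
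- **(F2)** The disc $C$ is stationary in $\gamma$. After either arc is deleted, the remaining loop of arcs is null-homotopic in the complement of $C$.

Performing all the surgeries, with one circle parameter for each type II vertex, gives $E^\Gamma_X\to T^k$.

**Lemma 1 (cancellation).** *Let $v$ be a vertex and $S$ a spanning tree of $\Gamma$. Let $P$ be the bundle obtained by surgery at some set of vertices not containing $v$. Then $P$ has a trivialization that is the identity outside the $V_w$ with $w\neq v$ and the handles $H_L$ of the leaves on edges of $S$.*

*Proof.* Order the vertices as $v=v_0,v_1,\dots,v_{2k-1}$, so that each $v_j$ with $j\ge1$ is joined to an earlier vertex by an edge of $S$. Let $H_j$ be the handle of the leaf of $v_j$ on that edge. It is disjoint from $V_{v_i}$ for $i>j$.

Let $P_j$ be obtained by performing only those of the given surgeries that occur at $v_j,\dots,v_{2k-1}$. Then $P_1=P$, and $P_{2k}$ is the product bundle.

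In $P_j$, the only surgery that can meet $V_{v_j}\cup H_j$ is the one at $v_j$. By (F1), there is an isomorphism $P_j\cong P_{j+1}$ that is the identity outside this region. Compose these isomorphisms. ∎

Watanabe's parameter space is $(S^0)^k\times T^k$, where each $S^0$ records whether a type I surgery is performed. He shows that the resulting $D^4$-bundle is bordant to a bundle over $S^k$, and the latter represents $\alpha_\Gamma$ (see [W2, §3] or [BW, §2]). By Lemma 1, the bundle is trivial over each component on which a surgery is omitted. Hence:

- **(F3)** If $f_\Gamma:T^k\to B\mathrm{Diff}(D^4)$ classifies $E^\Gamma_{D^4}$, the rational Hurewicz image of $\alpha_\Gamma$ is $\pm(f_\Gamma)_*[T^k]$.

**Lemma 2.** *Some type II vertex has a sphere leaf on an edge $e$ whose removal leaves $\Gamma$ connected.*

*Proof.* Direct each edge from its sphere leaf to its circle leaf. A type I vertex has in-degree 2 and out-degree 1. A type II vertex has in-degree 1 and out-degree 2.

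Choose a strongly connected component that no edge enters from outside. The sum of the in-degrees of its vertices is at most the sum of their out-degrees, so it contains a type II vertex $v$. The edge entering $v$ starts in the same component, so $v$ lies on a directed cycle. Let $e$ be the edge by which this cycle leaves $v$. ∎

## 3. Spinnings and commutators

Let $N$ be a compact connected oriented 4-manifold containing disjoint, neatly embedded, oriented arcs $A$ and $B$. Let $\mathcal E'$ be the space of pairs of embedded arcs that agree with $A$ and $B$ near $\partial N$. The two arcs of a pair are allowed to meet each other. Let $\mathcal E\subset\mathcal E'$ be the subspace of disjoint pairs. Put
$$G=\pi_1(\mathcal E,(A,B)),\qquad K=\ker(G\to\pi_1\mathcal E').$$

Fix paths from a basepoint of $N$ to the initial points of $A$ and $B$. During a loop in $\mathcal E$, each arc sweeps out an element of $\pi_2N$, called its *trace*.

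**Lemma 3.** *The subgroup $K$ is central in $G$. There is a surjective homomorphism $\sigma:\mathbb Z[\pi_1N]\to K$ such that*
$$[\xi,\zeta]=\sigma(\lambda(a,b))$$
*whenever $\xi$ is a loop moving only $A$, with trace $a$, and $\zeta$ is a loop moving only $B$, with trace $b$.*

*Proof.* We work in the component of $\mathcal E'$ containing $(A,B)$. Call a pair *singular* if its arcs meet in exactly one point and have independent tangent vectors there. Singular pairs form a stratum of codimension two. It is co-oriented by the orientations of $N$ and of the arcs.

A singular pair has a *label* $g\in\pi_1N$. It is obtained by following the first arc to the common point and returning along the second.

By transversality, a generic disc in $\mathcal E'$ with boundary in $\mathcal E$ leaves $\mathcal E$ only at finitely many singular pairs, where it crosses the stratum transversely. Its boundary is therefore a product of meridians of the stratum, one for each crossing, with exponents given by the crossing signs. In particular, meridians generate $K$.

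*Meridians with the same label are conjugate.* A singular pair is an embedded tree with four legs and fixed endpoints. Its homotopy class relative to the endpoints is determined by the homotopy classes of the two arcs and by the label. So two singular pairs with the same label are homotopic as trees.

They are also isotopic through singular pairs. Move the common point along its track in the homotopy, and match the tangent 2-frames, using that the space of 2-frames in $\mathbb R^4$ is connected. Then apply general position to the four legs. Meridians at the two pairs are therefore freely homotopic in $\mathcal E$.

*Meridians are central.* For $g\in\pi_1N$, choose a path $\delta$ from $A$ to $B$ representing $g$. Push a finger of $A$ along $\delta$, spin its tip once around $B$, and retract it. With the appropriate direction of spinning, this is a meridian $\sigma_g$ with label $g$. It is supported near $\delta$.

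Let $\omega$ be any loop in $\mathcal E$. It is stationary in some collar of $\partial N$. Slide the endpoints of $\delta$ along $A$ and $B$ into this collar. Then perturb the interior of $\delta$ off the two-dimensional set swept out by $\omega$. These moves do not change the class of $\sigma_g$, and the two loops now have disjoint supports. So they commute.

It follows that every meridian with label $g$ equals $\sigma_g$. Thus $g\mapsto\sigma_g$ defines a homomorphism $\sigma$ onto $K$, and $K$ is central.

*The formula.* The square $(s,t)\mapsto(\xi_s(A),\zeta_t(B))$ lies in $\mathcal E'$, and its boundary is the commutator $[\xi,\zeta]$ in $\mathcal E$. After a perturbation, its singular pairs correspond to the transverse intersection points of the two traces. Their labels and signs are those defining $\lambda(a,b)$, up to one universal sign, which we absorb into $\sigma$. ∎

We record two further facts.

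First, every $a\in\pi_2N$ is the trace of a loop moving only $A$. Represent $a$ by a loop of maps of an arc. By general position, it can be perturbed to a loop of embedded arcs disjoint from $B$. The same holds with $A$ and $B$ exchanged.

Second, frame $A$ and $B$, and let $G^{\mathrm{fr}}$ be the fundamental group of the space of framed disjoint pairs. The framings of an arc relative to its ends form a space equivalent to $\Omega SO(3)$. Since $\pi_2SO(3)=0$, the map $G^{\mathrm{fr}}\to G$ is injective. A loop changes the framing of each arc by an element of $\pi_1SO(3)\cong\pi_1SO(4)$, namely the value of $w_2(N)$ on its trace. So $G^{\mathrm{fr}}$ consists of the loops on both of whose traces $w_2$ vanishes. In particular, $K\subset G^{\mathrm{fr}}$.

## 4. Proof of Theorem A

**Proposition 4.** *Suppose $(*)$ holds with $w_2(a_i)=w_2(b_i)=0$. Then $E^\Gamma_X$ becomes trivial on the $m$-fold cover of one circle factor of $T^k$.*

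*Proof.* Choose $v$ and $e$ as in Lemma 2, and a spanning tree $S$ not containing $e$. Name the components $A,B,C$ of the string link at $v$ so that $B$ corresponds to the sphere leaf $L$ of $v$ on $e$. This is allowed because (F2) is symmetric in the two arcs.

*Step 1: enlarge the handlebody at $v$.* Let $Z$ be $X$ with an open collar of its boundary and an open ball slightly larger than $D$ removed. Then $Z$ has the same $\pi_1$, $\pi_2$ and $\lambda$ as $X$.

The standard string link is split. So there is a ball $D_B\subset D^4$ that contains $B$ as a standard arc and misses $A$ and $C$. The exterior $D_B\setminus\nu B$ is the summand $S^2\times D^2$ of $V_v$ around $L$.

Join this summand to $Z$ by a thin 1-handle $\tau\subset X$. Choose $\tau$ to miss all the handles $H_{L'}$ and, except at its foot, all the $V_w$. This is possible because the union of these sets is a thickening of $\Gamma$. Define
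$$N=(D^4\setminus\nu C)\cup\tau\cup Z,\qquad U=D_B\cup\tau\cup Z\subset N.$$
Removing the arcs gives submanifolds of $X$:
$$M=N\setminus\nu(A\cup B)=V_v\cup\tau\cup Z,\qquad W=U\setminus\nu B\subset M.$$
The submanifold $W\cup H_L\subset X$ is a copy of $U$.

Take the basepoint of $N$ in $Z$, and choose its path to $B$ inside $U$. We regard $a_i,b_i$ as elements of $\pi_2N$. They still satisfy $(*)$.

*Step 2: define a monodromy homomorphism.* Let $P\to T^{k-1}$ be the bundle obtained by surgery at every vertex except $v$. It contains the product $M\times T^{k-1}$.

By isotopy extension, a loop of framed pairs of arcs in $N$ determines a diffeomorphism of $M$ relative to its boundary. Extending by the identity gives a bundle automorphism of $P$. This defines a homomorphism
$$\rho:G^{\mathrm{fr}}\to\pi_0\mathrm{Aut}(P),$$
with the usual convention on the order of composition. By construction, $E^\Gamma_X$ is the mapping torus of $\rho(\gamma)$.

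The handles on edges of $S$ miss $W$, since $e\notin S$. By Lemma 1, there is a trivialization
$$P\cong X\times T^{k-1}\quad\text{that is the identity on }W\times T^{k-1}.\tag{1}$$

*Step 3: loops of $B$ inside $U$ lie in $\ker\rho$.* Let $\zeta\in G^{\mathrm{fr}}$ be a loop in which $A$ is fixed and $B$ moves inside $U$. Its diffeomorphism $\phi$ is supported in $W$. Under (1), the class $\rho(\zeta)$ is therefore represented by $\phi\times\mathrm{id}$, where $\phi$ is extended by the identity to $X$.

On $W\cup H_L\cong U$, this extension is the endpoint of the ambient isotopy extending $\zeta$. That isotopy is relative to $\partial U$. Hence $\phi$ is isotopic to the identity in $X$, and $\rho(\zeta)=1$.

*Step 4: factor $\gamma^m$.* By (F2), $\gamma\in K$. By Lemma 3, $\gamma=\sigma(r)$ for some $r\in\mathbb Z[\pi_1N]$.

Choose loops $\xi_i$ moving only $A$, with traces $ra_i$. Choose loops $\zeta_i$ moving only $B$, inside $U$, with traces $b_i$. All these loops lie in $G^{\mathrm{fr}}$, because $w_2$ vanishes on their traces. Lemma 3 gives
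$$\gamma^m=\sigma\Big(r\sum_i\lambda(a_i,b_i)\Big)=\sigma\Big(\sum_i\lambda(ra_i,b_i)\Big)=\prod_i[\xi_i,\zeta_i].$$
By Step 3, $\rho(\zeta_i)=1$ for all $i$. Therefore $\rho(\gamma)^m=1$.

The pullback of $E^\Gamma_X$ to the $m$-fold cover of the circle belonging to $v$ is the mapping torus of $\rho(\gamma)^m$. It is thus isomorphic to $P\times S^1$, which is trivial by (1). ∎

We now pass from tori to spheres. Write $\mathcal M=B\mathrm{Diff}(D^4)$, and let $j:\mathcal M\to B\mathrm{Diff}(X)$ be induced by $D\subset X$.

**Lemma 5.** *Suppose $\partial X\neq\emptyset$. Let $f:T^k\to\mathcal M$ be a map such that $jf$ is null-homotopic. If $\alpha\in\pi_k\mathcal M\otimes\mathbb Q$ has Hurewicz image $f_*[T^k]$, then $j_*\alpha=0$.*

*Proof.* The space $\mathcal M$ is a connected algebra over the little 4-discs operad, hence a fourfold loop space. The abelian group $[T^k,\mathcal M]$ acts on $[T^k,B\mathrm{Diff}(X)]$ by fibrewise boundary connected sum. The classes killed by $j$ form the stabilizer of the trivial bundle. So they form a subgroup $R$, which is also closed under precomposition with self-maps of $T^k$.

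For nonempty $J\subset\{1,\dots,k\}$, let $q_J:T^k\to S^{|J|}$ be the projection onto the coordinates in $J$, followed by the collapse onto the top cell. The standard splitting $\Sigma T^k\simeq\bigvee_J\Sigma S^{|J|}$ gives
$$f=\sum_J\beta_J\,q_J,\qquad\beta_J\in\pi_{|J|}\mathcal M.$$
Setting the coordinates outside a subset $J'$ equal to the basepoint shows that $\sum_{J\subset J'}\beta_Jq_J\in R$. By induction on $|J'|$, each $\beta_Jq_J$ lies in $R$.

Write $\beta q$ for the term with $J=\{1,\dots,k\}$. Then $j\beta q$ is null-homotopic. Let $T'$ be the $(k-1)$-skeleton of $T^k$. In the cofibre sequence
$$T^k\xrightarrow{\,q\,}S^k\to\Sigma T',$$
the second map is null-homotopic, again by the splitting. Exactness of the Puppe sequence gives $j_*\beta=0$.

It remains to compare $\beta$ with $\alpha$. The assignment $g\mapsto g_*[T^k]$ is additive modulo decomposables in the Pontryagin ring $H_*(\mathcal M;\mathbb Q)$. It vanishes on $\beta_Jq_J$ when $|J|<k$. So the Hurewicz images of $\alpha$ and $\beta$ agree modulo decomposables. By Milnor–Moore [MM], this ring is the free graded-commutative algebra on $\pi_*\mathcal M\otimes\mathbb Q$. Hence $\alpha=\beta$ rationally. ∎

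*Proof of Theorem A.* The second assertion is Proposition 4.

For the first, replace $(a_i,b_i,m)$ by $(2a_i,2b_i,4m)$, so that $w_2$ vanishes on all the classes. Removing an open ball from $X$ preserves $(*)$, and vanishing for the smaller manifold implies vanishing for $X$. So assume $\partial X\neq\emptyset$.

Let $f$ be the composite of $f_\Gamma$ with the cover in Proposition 4. Then $jf$ is null-homotopic. By (F3), $f_*[T^k]$ is the Hurewicz image of $\pm m\alpha_\Gamma$. Lemma 5 gives $\alpha_\Gamma^X=0$, and these classes span $\mathcal W_k$. ∎

**Lemma 6.** *If $X$ is closed, $\pi=\pi_1X$ is finite and $b_2(X)>0$, then $X$ satisfies $(*)$.*

*Proof.* Put $V=\pi_2X\otimes\mathbb Q=H_2(\widetilde X;\mathbb Q)$. The equivariant Euler characteristic of $\widetilde X$ gives an isomorphism of representations
$$V\oplus\mathbb Q^2\cong\mathbb Q[\pi]^{\,2+b_2(X)}.$$
By semisimplicity, $V$ has a free summand of rank one. Let $a$ generate it. By Poincaré duality $\lambda$ is nonsingular on $V$, so $\lambda(a,b)=1$ for some $b\in V$. Clear denominators. ∎

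*Proof of Corollary D.* Let $F$ be the group of diffeomorphisms of $\mathbb{CP}^2$ fixing the line pointwise. By isotopy extension, the cokernel in question is the kernel of
$$\pi_{k-1}F\otimes\mathbb Q\to\pi_{k-1}\mathrm{Diff}(\mathbb{CP}^2)\otimes\mathbb Q.$$

The normal derivative maps $F$ to the automorphism group of the normal bundle. The identity component of that group is equivalent to $\mathrm{Map}(S^2,SO(2))\simeq S^1$. The homotopy fibre is $\mathrm{Diff}(D^4)$, because the exterior of a line is a ball. Since $\pi_kS^1=0$, the space $\mathcal W_k$ injects into $\pi_{k-1}F\otimes\mathbb Q$. It lies in the kernel by Theorem A. ∎

## 5. Proofs of Theorems B and C

Let $\mathrm{Sm}(X)$ be the homotopy fibre of $B\mathrm{Diff}(X)\to B\mathrm{Homeo}(X)$. There is an exact sequence
$$\pi_k\mathrm{Diff}(X)\to\pi_k\mathrm{Homeo}(X)\to\pi_k\mathrm{Sm}(X)\to\pi_kB\mathrm{Diff}(X).\tag{2}$$

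Let $\mathcal L(X)$ be the space of vector bundle structures on the tangent microbundle of $X$ that are standard near the boundary. It is a space of sections of a bundle with fibre $\mathrm{Top}(4)/O(4)$, based at the structure $\ell_0$ given by the smooth structure. There is a natural map $\mathrm{Sm}(X)\to\mathcal L(X)$. Its composite with $\mathrm{Homeo}(X)\to\mathrm{Sm}(X)$ is the orbit map
$$d:\mathrm{Homeo}(X)\to\mathcal L(X),\qquad d(h)=h^*\ell_0.$$

The Alexander trick lifts $\alpha^X$ to a class $s(\alpha)\in\pi_k\mathrm{Sm}(X)\otimes\mathbb Q$, linearly in $\alpha$. Let $\ell(\alpha)$ be its image in $\pi_k\mathcal L(X)\otimes\mathbb Q$. We use two known results.

- **(LX)** Suppose $k=2$, or $\partial X\ne\emptyset$, or $X$ has zero signature. If $\alpha\in\mathcal W_k$ and $I(\alpha)\ne0$, then $\ell(\alpha)\neq0$. This is what Lin and Xie establish in proving [LX, Theorem 1.11]; see the end of [LX, §2].
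- **(FQ)** For $i\le4$, the group $\pi_i(\mathrm{Top}(4)/O(4))$ vanishes, except that $\pi_3=\mathbb Z/2$ [FQ, §§8.3, 8.7]. By obstruction theory, $\mathcal L(X)$ is therefore connected when $X$ is closed and simply connected.

By (2),
$$\alpha^X=0\quad\Longrightarrow\quad\ell(\alpha)\in d_*\big(\pi_k\mathrm{Homeo}(X)\otimes\mathbb Q\big).\tag{3}$$

### Proof of Theorem C

By (2), the cokernel in part 1 is isomorphic to the kernel of
$$\pi_k\mathrm{Sm}(X)\otimes\mathbb Q\to\pi_kB\mathrm{Diff}(X)\otimes\mathbb Q.$$
This kernel contains $s(\mathcal W_k)$ by Theorem A. Under the stated hypotheses, (LX) gives $\dim s(\mathcal W_k)\ge\dim\mathcal A_k$. Since $\mathcal A_2\neq0$, part 1 follows.

For part 2, Theorem A, (3) and (LX) give $\theta\in\pi_2\mathrm{Homeo}(X)$ such that $d_*\theta$ has infinite order. Use $\theta$ as the clutching map of a bundle over $S^3$.

Suppose its vertical tangent microbundle has a vector bundle structure. Over each hemisphere this gives a map $D^3\to\mathcal L(X)$, and the two boundary maps differ by the action of $\theta$. Hence $z\mapsto\theta(z)^*\ell'$ is null-homotopic for some $\ell'\in\mathcal L(X)$. By (FQ) we may replace $\ell'$ by $\ell_0$. Then $d_*\theta=0$, a contradiction. ∎

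### Proof of Theorem B(1)

If $b_2(X)>0$, the conjecture fails by Theorem A and Lemma 6.

Otherwise $X$ is a homotopy sphere. Choose $x_0\notin D$, and let $\mathrm{ev}:\mathcal L(X)\to\mathrm{Top}(4)/O(4)$ be evaluation at $x_0$. The structures representing $\ell(\alpha)$ are standard outside $D$, so $\mathrm{ev}_*\ell(\alpha)=0$. By (3) and (LX), it suffices to prove that for $\theta\in\pi_k\mathrm{Homeo}(X)$,
$$\mathrm{ev}_*d_*\theta=0\quad\Longrightarrow\quad d_*\theta=0.\tag{4}$$

Statement (4) depends only on the topological manifold and the path component of $\ell_0$. By Freedman's theorem, $X$ is homeomorphic to $S^4$. By (FQ), we may therefore assume that $X$ is the round sphere.

The map $d$ sends $O(5)$ to the basepoint, so $d_*$ factors through $\pi_k(\mathrm{Homeo}(S^4),O(5))$. Identify $\mathrm{Top}(4)$ with the group of homeomorphisms fixing both $x_0$ and $-x_0$, acting on $S^4\setminus\{-x_0\}\cong\mathbb R^4$. Its inclusion into the stabilizer of $x_0$ is a homotopy equivalence, because $S^4\setminus\{x_0\}$ is contractible. Since $O(5)$ is transitive on $S^4$, inclusion gives an isomorphism
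$$\pi_k(\mathrm{Top}(4),O(4))\cong\pi_k(\mathrm{Homeo}(S^4),O(5)).$$

On the left-hand group, $\mathrm{ev}_*d_*$ is the standard isomorphism onto $\pi_k(\mathrm{Top}(4)/O(4))$. So if $\mathrm{ev}_*d_*\theta=0$, the relative class of $\theta$ vanishes, and $d_*\theta=0$. ∎

### Proof of Theorem B(2)

By (3) and (LX), it suffices to show that $d_*=0$ on $\pi_k\mathrm{Homeo}(X)$ for $k\geq 2$.

Take a based family of homeomorphisms parametrized by $S^k$. Since $S^k$ is simply connected, it lifts to a based family of homeomorphisms $h$ of $\widetilde X$ that commute with deck transformations. By compactness, there is a constant $c$ with $\operatorname{dist}(hy,y)\le c$ for all $y$ and all $h$ in the family.

By the Cartan–Hadamard theorem, each map $\exp_x^{-1}:\widetilde X\to T_x\widetilde X$ is a 1-Lipschitz diffeomorphism. The tangent microbundle of $X$ is thus represented by the $\mathbb R^4$-bundle $\widetilde X\times_{\pi_1X}\widetilde X\to X$, with the diagonal as zero section. The structure $\ell_0$ is given by the equivariant family of charts $\exp_x^{-1}$. The structure $h^*\ell_0$ is given by the charts
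$$y\mapsto\exp_{hx}^{-1}(hy).$$

We deform the second family of charts to the first in two steps. Let $x_t$, for $0\le t\le1$, be the geodesic from $hx$ to $x$. First use the charts
$$y\mapsto\exp_{x_t}^{-1}(hy)-\exp_{x_t}^{-1}(hx).$$
Put $g_x=\exp_x^{-1}\circ h\circ\exp_x$ and $u=\exp_x^{-1}y$. At $t=1$ the chart is $g_x(u)-g_x(0)$.

The Lipschitz property gives $|g_x(u)-u|\le c$. Now replace $g_x$ by
$$u\mapsto\varepsilon\, g_x(u/\varepsilon),$$
and let $\varepsilon$ decrease from $1$ to $0$. These homeomorphisms move points by at most $\varepsilon c$. So the deformation extends continuously to $\varepsilon=0$, where the chart is $\exp_x^{-1}$.

Both deformations are equivariant, continuous in $x$ and $h$, and constant when $h=\mathrm{id}$. They give a null-homotopy of the family $h^*\ell_0$. ∎
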